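\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}

\title[Stability of a singular vortex dynamics for large data]{Stability of a singular vortex dynamics under large and rough perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The selfsimilar solutions of the binormal flow form a corner in finite time. We prove that a corner with exactly the same angle is formed after any perturbation of the filament function in $H^s(\R)$, $s>-\frac12$, whatever its size. Before, at and after the singular time, the tangent vector is the selfsimilar one up to a H\"older continuous field of rotations. The range of $s$ is optimal. To go through the singularity we show that the binormal flow extends uniquely to a continuous group on a class containing all locally injective rectifiable curves that straighten at infinity in an integral sense.
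\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the formation of corners by the binormal flow
\begin{equation}\label{BF}
\chi_t=\chi_x\wedge\chi_{xx},
\end{equation}
where $\chi(t,\cdot)$ is a curve of $\R^3$ parametrized by arclength. The equation goes back to Da Rios \cite{DaR} and models the motion of a thin vortex tube. The tangent $T=\chi_x$ is a Schr\"odinger map into the sphere, $T_t=T\wedge T_{xx}$. By a \emph{regular solution} we mean a solution which is continuous together with its first three $x$-derivatives, and whose curvature is bounded on compact intervals of time.

For each $a>0$ there is a selfsimilar solution $\chi_a(t,x)=\sqrt t\,G_a(x/\sqrt t)$, $t>0$, with curvature $a/\sqrt t$ and torsion $x/2t$. Guti\'errez, Rivas and Vega \cite{GRV} proved that it tends, as $t\to0$, to a broken line $\chi_a(0,x)=A_a^\pm x$, $\pm x\ge0$, and that the angle $\theta$ between $A^+_a$ and $-A^-_a$ is given by
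\begin{equation}\label{angle}
\sin\frac\theta2=e^{-\pi a^2/2}.
\end{equation}
The rates of convergence are
\begin{equation}\label{rates}
|\chi_a(t,x)-\chi_a(0,x)|\le 2a\sqrt{|t|},\qquad |T_a(t,x)-A_a^\pm|\le \frac{4a\sqrt{|t|}}{|x|}\quad(\pm x>0).
\end{equation}
The second one follows from the identity $(T_a+2ab_a/x)_x=-2ab_a/x^2$ at $t=1$, where $b_a$ is the binormal. As in \cite{BV4}, we continue $\chi_a$ to negative times by $\chi_a(-t,x)=\varrho\,\chi_a(t,-x)$, with $\varrho$ the rotation of angle $\pi$ around $A_a^+-A_a^-$. Then \eqref{rates} holds for all $t$.

Perturbations of $\chi_a$ are described through the transformation of Hasimoto \cite{Ha}, in the form due to Koiso \cite{Ko}. A curve has \emph{filament function} $\psi$ if it has a direct orthonormal frame $(T,N_1,N_2)$ such that, with $N=N_1+iN_2$,
\begin{equation}\label{frame}
T_x=\Re(\overline\psi N),\qquad N_x=-\psi T.
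\end{equation}
Bounded classical solutions of $i\psi_t+\psi_{xx}+\frac12(|\psi|^2-A(t))\psi=0$, with $A$ real, are filament functions of regular solutions of \eqref{BF}. When $A(t)=a^2/t$, the change of unknown
\begin{equation}\label{pc}
\psi(t,x)=\frac{e^{ix^2/4t}}{\sqrt t}\,\overline v\Big(\frac1t,\frac xt\Big)
\end{equation}
leads to
\begin{equation}\label{GP}
iv_\tau+v_{yy}+\frac1{2\tau}(|v|^2-a^2)v=0,
\end{equation}
and $\chi_a$ corresponds to $v=a$. In particular $\chi_a(1)$ has filament function $\psi_a(x)=ae^{ix^2/4}$.

The stability of the corner was studied by Banica and Vega through the long range scattering of \eqref{GP}. In \cite{BV1} they took $a$ small and constructed, from small asymptotic states in a weighted subspace of $\dot H^{-2}\cap H^3\cap W^{3,1}$, solutions whose trace at $t=0$ lies in a thin cone around $\chi_a(0)$. In \cite{BV2} they removed the smallness of $a$ and proved asymptotic completeness for small data. In \cite{BV3,BV4} they recovered the exact angle, continued the solution to $t<0$, and solved the initial value problem for small regular perturbations of a corner; see also Gu\'erin \cite{Gu}. The most general stability statement we know is Theorem 1.3 of \cite{BV4}. It assumes that $u=v(1)-a$ is small, in terms of $a$, both in $H^4$ and in the norm $\||\xi|^{2\sigma}\hat u\|_{L^\infty(|\xi|\le1)}$ for some $0<\sigma<\frac14$. Polygonal lines with vertices at integer values of $x$ were treated in \cite{BV5}. We refer to \cite{DMV} for a recent survey.

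Our purpose is to remove the smallness, the regularity and the low frequency condition. We first need a notion of solution that survives the singular time. From now on a \emph{curve} is a Lipschitz map $\chi:\R\to\R^3$ with $|\chi'|=1$ almost everywhere. We set
$$\beta_\chi(x)=1-|\chi(x+1)-\chi(x)|,\qquad \X=\{\chi \text{ curve}:\ \beta_\chi\in L^1(\R)\}.$$
We say that $\chi_j\to\chi$ in $\X$ if $\chi_j\to\chi$ locally uniformly and $\beta_{\chi_j}\to\beta_\chi$ in $L^1$. Given the first condition, the second one means that $\int_{|x|>L}\beta_{\chi_j}\to0$ as $L\to\infty$, uniformly in $j$. Since the tangents are unit vectors, they converge in $L^2_{loc}$.

Curves that retrace their own path have to be excluded. For $p\in\R^3$ let $[p]=\sum p_k\sigma_k$, where the $\sigma_k$ are the Pauli matrices. Define the transfer matrix $\Gamma(x',x,\lambda)$, $\lambda\in\CC$, by
\begin{equation}\label{transfer}
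\partial_{x'}\Gamma=\frac{i\lambda}2[T(x')]\,\Gamma,\qquad \Gamma(x,x,\lambda)=I.
\end{equation}
We call $\chi$ \emph{reduced} if there are no $x<x'$ with $\Gamma(x',x,\cdot)\equiv I$, and we denote by $\X_{\rm red}$ the set of reduced curves of $\X$.

\begin{theorem}\label{flow}
The set $\X_{\rm red}$ contains all the locally injective curves of $\X$. There is a unique continuous map $(t,\chi_0)\mapsto S(t)\chi_0$ from $\R\times\X_{\rm red}$ to $\X_{\rm red}$ which gives the classical solution of \eqref{BF} when $\chi_0$ is smooth and has compactly supported curvature. It satisfies $S(t+t')=S(t)S(t')$. Moreover, every regular solution with $\chi(t_0)\in\X$ for some $t_0$ is given by $\chi(t)=S(t-t_0)\chi(t_0)$.
\end{theorem}

The theorem applies to any polygonal line with finitely many vertices and no zero angle, wherever the vertices are. It also applies to any embedded curve whose tangent differs from a constant on each half-line by an $L^2$ function. This is half a derivative below the scaling invariant regularity $T\in\dot H^{1/2}$. The orbits of $S$ solve \eqref{BF} in the weak sense of Jerrard and Smets \cite{JS}, see \S\ref{weak}.

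The system \eqref{frame} defines a curve of class $\mathcal C^1$ as soon as $\psi\in H^s_{loc}$ with $s>-\frac12$; this is recalled in the Appendix. We can now state the main result. Perturbations in $H^s$ with $s>0$ are covered by the case $s=0$.

\begin{theorem}\label{stab}
Let $a>0$, $-\frac12<s\le0$ and $0<\gamma<s+\frac12$. There are $C,c>0$, depending only on $a,s,\gamma$, with the following property. Let $w\in H^s(\R)$ be arbitrary, and $\mu=\|w\|_{H^s}$. Let $\chi(1)$ be the curve with filament function $\psi_a+w$ which has the position and the frame of $\chi_a(1)$ at $x=0$. Then $\chi(1)\in\X_{\rm red}$. Set $\chi(t)=S(t-1)\chi(1)$.

There is a map $R:\R^2\to SO(3)$ with $R(1,0)=I$ such that, for all $z=(t,x)$ and $z'=(t',x')$ with $\rho:=|x'-x|+|t'-t|^{1/2}\le1$,
\begin{equation}\label{holder}
|R(z')-R(z)|\le C\mu\rho^\gamma,
\end{equation}
and, if also $\mu\rho^\gamma\le c$,
\begin{equation}\label{taylor}
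\big|\chi(z')-\chi(z)-R(z)\big(\chi_a(z')-\chi_a(z)\big)\big|\le C\mu\rho^{1+\gamma}.
\end{equation}
Moreover the following holds.

(i) The tangent vector exists and is continuous on $\R^2\setminus\{(0,0)\}$, where
$$T(t,x)=R(t,x)\,T_a(t,x).$$

(ii) For $|t|\le1$ with $\mu|t|^{\gamma/2}\le c$,
$$|\chi(t,x)-\chi(0,x)|\le 2a\sqrt{|t|}+C\mu|t|^{\frac{1+\gamma}2},\qquad |T(t,x)-T(0,x)|\le\frac{4a\sqrt{|t|}}{|x|}+C\mu|t|^{\frac\gamma2}.$$

(iii) The curve $\chi(0)$ has exactly one corner. It is located at $x=0$ and its angle is given by \eqref{angle}. More precisely, $R_0=R(0,0)$ satisfies $|R_0-I|\le C\mu$ and
$$|T(0,x)-R_0A_a^\pm|\le C\mu|x|^\gamma,\qquad 0<\pm x\le1.$$

(iv) If $e^{-ix^2/4}w\in H^k$ for an integer $k\ge3$, then $\chi$ is a regular solution for $t>0$. Its filament function is \eqref{pc}, where $v\in a+\mathcal C((0,\infty),H^k)$ solves \eqref{GP}.
\end{theorem}

By (iv), the solutions of \cite{BV1} and of Theorem 1.3 of \cite{BV4} are, for $t\ge0$ and up to the symmetries of the equation, among those of Theorem \ref{stab}. For them (ii) improves the rate of convergence of the tangent from $t^{\frac16-}$ to $t^{\frac14-}$. By \eqref{taylor}, the parabolic blow-ups of $\chi$ at $(0,0)$ converge to $R_0\chi_a$ on both sides of the singular time. The same estimates hold when the perturbation is prescribed at $t=0$, see \S\ref{ivp}.

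The range $s>-\frac12$ is the one in which Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved that the cubic NLS is well-posed; notice that $\psi_a$ lies in none of these spaces. We check in \S\ref{sharp} that it is optimal. For $s<-\frac12$ there are arbitrarily small smooth perturbations that suppress the singularity, and for $s=-\frac12$ the norm of $w$ controls no modulus of continuity of $R$. Also, $\gamma$ cannot exceed $s+\frac12$. We do not decide whether some weaker form of the corner survives at $s=-\frac12$, and we do not study higher regularity for $t<0$.

The proofs do not use the scattering theory of \eqref{GP}. They rely on the Lax pair \cite{ZS,Ta} and on Sym's formula \cite{Sy} for the curve. The basic fact is that the Jost solutions are bounded by one in the upper half-plane, for data of any size and in the presence of solitons. By Liouville's theorem this bound determines the solution, provided that their Wronskian has no exponential factor, and we show that this happens exactly for reduced curves. For $\chi_a$ the Wronskian is a nonzero constant. Hence the quotient of the Jost matrices of $\chi$ and $\chi_a$ is bounded and holomorphic, and $R(t,x)$ is obtained as its value at infinity. The rate at which this value is reached is governed by a conserved quantity, which we estimate at $t=1$.

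Several of these ideas have precedents. Constructing integrable flows by factorization goes back to Sato and to Segal and Wilson \cite{SW}. For NLS see Bilman and Miller \cite{BM}, who use entire fundamental solutions, and Kotani, Wang, Xu and Zhang \cite{KWXZ}, who treat smooth bounded data. Dividing by an explicit model solution is standard since Deift and Zhou \cite{DZ}. Lemma \ref{jost} is a counterpart for curves of the Szeg\H o type theorems of Bessonov and Denisov \cite{BD}. Proposition \ref{type} uses a height function in the manner of Hambly and Lyons \cite{HL}, and is related to the problem of recovering the length of a path from its signature, for which see \cite{Me}. Lemma \ref{local} is a local trace formula in the spirit of Killip \cite{Ki}.

Section \ref{sjost} deals with the Jost solutions of a fixed curve, and Theorem \ref{flow} is proved in \S\ref{sflow}. In \S\ref{sscatt} we estimate the effect of $w$ on the scattering data. In \S\ref{ssing} we deduce Theorem \ref{stab}, except for part (iv), which is proved in \S\ref{sfurther} together with some complements. The Appendix collects standard facts about frames and products.

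\section{The Jost solutions of a curve}\label{sjost}

We write $|\cdot|$ for the norm of $\CC^2$ and for the operator norm, and $\CC_+$ for the open upper half-plane. The matrix $\Gamma$ of \eqref{transfer} is entire in $\lambda$, belongs to $SU(2)$ for real $\lambda$, and satisfies
\begin{equation}\label{Gamma}
|\Gamma(x',x,\lambda)|\le e^{|\Im\lambda||x'-x|/2},\qquad \partial_\lambda\Gamma(x',x,0)=\frac i2[\chi(x')-\chi(x)].
\end{equation}

\subsection{Existence and continuity}
Let $\chi\in\X$. We call \emph{Jost solutions} two $\CC^2$-valued functions $m_\pm(x,\lambda)$, holomorphic in $\lambda\in\CC_+$, such that
\begin{equation}\label{m}
m_\pm'=\frac{i\lambda}2([T]\mp1)m_\pm,\qquad |m_\pm|\le1,
\end{equation}
and $|m_\pm(x,i)|\to1$ as $x\to\pm\infty$. Replacing $\chi(x)$ by $\chi(-x)$ exchanges $m_+$ and $m_-$, so we only discuss $m_+$.

Let $m\ne0$ solve the differential equation of $m_+$, and let $\nu$ be the unit vector of $\R^3$ with coordinates $\langle\sigma_km,m\rangle/|m|^2$. From $[p][q]=p\cdot q+i[p\wedge q]$ we get
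\begin{equation}\label{mono}
(\log|m|^2)'=\Im\lambda\,(1-T\cdot\nu)=\frac{\Im\lambda}2|T-\nu|^2,
\end{equation}
so $|m|$ is nondecreasing. When $\lambda=i\kappa$ we also get
\begin{equation}\label{nu}
\nu'=-\kappa\big(T-(T\cdot\nu)\nu\big),\qquad |\nu'|\le\kappa|T-\nu|.
\end{equation}
Finally, for any Lipschitz field $p$ of unit vectors,
\begin{equation}\label{beta}
\beta_\chi(x)\le\frac12\int_x^{x+1}|T(y)-p(x)|^2dy\le\int_x^{x+1}\big(|T-p|^2+|p'|^2\big).
\end{equation}

\begin{lemma}\label{jost}
Let $\chi\in\X$.

(a) The Jost solution $m_+$ exists, and $|m_+(x,\lambda)|\to1$ as $x\to+\infty$ for every $\lambda\in\CC_+$. Any holomorphic solution of \eqref{m} with the upper sign equals $f(\lambda)m_+$, with $f$ holomorphic and $|f|\le1$. In particular $m_+$ is unique up to a constant of modulus one.

(b) For all $L$ we have
$$\frac18\int_L^\infty\beta_\chi\le\log\frac1{|m_+(L,i)|}\le C\int_{L-1}^\infty\beta_\chi,$$
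the second inequality provided that the last integral is less than an absolute constant.

(c) If $\chi_j\to\chi$ in $\X$, a subsequence of $m_{j,+}$ converges locally uniformly to a Jost solution of $\chi$.
\end{lemma}

\begin{proof}
Suppose that $B=\int_{L-1}^\infty\beta_\chi$ is small. As $\beta_\chi$ is $2$-Lipschitz, the chord $\overline T(x)=\chi(x+1)-\chi(x)$ has length at least $\frac12$ for $x\ge L$. Set $p=\overline T/|\overline T|$ and $\omega=|T-p|^2+|p'|^2$. We claim that
\begin{equation}\label{omega}
\int_L^\infty\omega\le CB.
\end{equation}
Let $\Omega(k)=\|T(\cdot+k)-T\|_{L^2(L,\infty)}$. Integrating over $x>L-1$ the relation
$$\int_0^1\!\!\int_0^1|T(x+k)-T(x+k')|^2dk\,dk'=2(1-|\overline T(x)|^2)\le4\beta_\chi(x)$$
gives $\int_0^1(1-k)\Omega(k)^2dk\le2B$. We average $\Omega(k)\le\Omega(k')+\Omega(k+k')$ over $0<k'<\frac14$ and get $\Omega(k)^2\le CB$ for $0<k\le\frac12$. Since $\Omega(2k)\le2\Omega(k)$, this extends to $k\le1$. Now \eqref{omega} follows from $|T-p|\le2|T-\overline T|$ and $|p'|\le2|T(\cdot+1)-T|$.

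For $L'>L$, let $m$ be the solution whose value at $L'$ is a unit vector, independent of $\lambda$, with $\nu(L')=p(L')$. By \eqref{mono}, $|m|\le1$ for $x\le L'$ and $\lambda\in\CC_+$. Take $\lambda=i$ and $q=|m|^2(1+\nu\cdot p)/2$. By \eqref{mono} and \eqref{nu},
$$(\log q)'=\frac{(\nu-T)\cdot(p-T)+(\nu-p)\cdot p'}{1+\nu\cdot p}.$$
Where $\nu\cdot p\ge0$, this is at most $\frac14|T-\nu|^2+3\omega=(\log|m|)'+3\omega$. So, as long as $\nu\cdot p\ge0$ on $[x,L']$,
$$|m(x,i)|\,\frac{1+\nu\cdot p(x)}2\ge\exp\Big(-3\int_x^\infty\omega\Big).$$
For $B$ small the right-hand side is larger than $\frac23$, which forces $\nu\cdot p(x)>\frac13$. By continuity the inequality holds on all of $[L,L']$. Letting $L'\to\infty$ along a subsequence, Montel's theorem gives a Jost solution that satisfies the upper bound in (b). The lower bound follows from \eqref{mono}, \eqref{nu} and \eqref{beta} with $p=\nu$.

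Harnack's inequality, applied to $1-\Re\langle m_+(x,\lambda),m_+(x,i)\rangle\ge0$, shows that $|m_+(x,\lambda)|\to1$ for every $\lambda$. If $m$ is another bounded solution, $\det(m_+,m)$ is bounded and is a multiple of $e^{-i\lambda x}$, so it vanishes. Hence $m=fm_+$, and $|f|\le1$ by letting $x\to\infty$. If $|f(i)|=1$, then $f$ is constant. This proves (a).

For (c), a subsequence converges by the theorems of Montel and Ascoli, and the limit satisfies \eqref{m}. It is normalized at $+\infty$ because the upper bound in (b) is uniform in $j$.
\end{proof}

\subsection{The Wronskian of a reduced curve}
The Wronskian
$$D(\lambda)=\det(m_+(x,\lambda),m_-(x,\lambda))$$
does not depend on $x$, and $|D|\le1$.

We recall some facts from \cite[Theorems 9 and 10]{dB}. The quotients of bounded holomorphic functions on $\CC_+$ form a field $\mathcal N$. The \emph{mean type} of a nonzero $f\in\mathcal N$ is the real number $h(f)$ such that $e^{-ih(f)\lambda}$ is the exponential factor in its Nevanlinna factorization, and $h(0)=-\infty$. One has
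$$h(fg)=h(f)+h(g),\qquad h(f+g)\le\max(h(f),h(g)).$$
For holomorphic $f\in\mathcal N$ one has $h(f)=\limsup_{\kappa\to\infty}\kappa^{-1}\log|f(i\kappa)|$. If $|f|\le1$ on $\CC_+$, or if $f\in\mathcal N$ is entire and $|f|\le1$ on $\R$, then
\begin{equation}\label{PL}
|f(\lambda)|\le e^{h(f)\Im\lambda},\qquad\lambda\in\CC_+.
\end{equation}
For a vector or a matrix, $h$ denotes the maximum over the entries, and \eqref{PL} remains true.

Let $\Gamma$ be an entire matrix with entries in $\mathcal N$, with values in $SU(2)$ on $\R$, and with $\Gamma(0)=I$. Then $|\Gamma(\overline\lambda)|=|\Gamma(\lambda)|\ge1$. By \eqref{PL}, Liouville's theorem and Bernstein's inequality,
\begin{equation}\label{liouville}
h(\Gamma)\le0\ \Longrightarrow\ \Gamma\equiv I,\qquad\text{and}\qquad|\partial_\lambda\Gamma(0)|\le h(\Gamma).
\end{equation}

\begin{proposition}\label{type}
For $\chi\in\X$ the following are equivalent:

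(a) $\chi$ is reduced;

(b) every point has a neighbourhood containing no pair $x<x'$ with $\Gamma(x',x,\cdot)\equiv I$;

(c) $h(D)=0$.

\noindent In particular, by \eqref{Gamma}, locally injective curves of $\X$ are reduced.
\end{proposition}

\begin{proof}
Clearly (a) implies (b). If $\Gamma(x',x,\cdot)\equiv I$ with $x<x'$, then $m_+(x)=e^{i\lambda(x'-x)/2}m_+(x')$ and $h(D)<0$. So (c) implies (a).

Assume (b). Set $y_\pm=e^{\pm i\lambda x/2}m_\pm$, so that $y_\pm(x')=\Gamma(x',x)y_\pm(x)$, and define
$$H(x)=h(y_+(x)).$$
This function is finite, $\frac12$-Lipschitz by \eqref{Gamma}, and $H(x)\le-x/2$. We first prove that for $x<x'$
\begin{equation}\label{tree}
h(\Gamma(x',x))\le H(x)+H(x')-2\min_{[x,x']}H.
\end{equation}
Inverting a component of $y_+(x)$ of maximal mean type, we find $u(x)\in\mathcal N^2$ with $\det(y_+(x),u(x))=1$ and $h(u(x))=-H(x)$. Since $\det\Gamma=1$,
$$\Gamma(x',x)u(x)=u(x')+k(x',x)y_+(x'),\qquad k(x',x)=\det(\Gamma(x',x)u(x),u(x')).$$
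The first formula shows that $k(x'',x)=k(x'',x')+k(x',x)$. The second one shows that $h(k(x',x))\le\frac12|x'-x|-H(x)-H(x')$. Using finer and finer partitions of $[x,x']$ we obtain
\begin{equation}\label{cocycle}
h(k(x',x))\le-2\min_{[x,x']}H.
\end{equation}
We now write $\Gamma(x',x)=\big(y_+(x'),\,u(x')+k\,y_+(x')\big)\big(y_+(x),\,u(x)\big)^{-1}$. Its entries are sums of terms of mean type at most $\pm(H(x')-H(x))$ or $h(k)+H(x)+H(x')$, and \eqref{tree} follows.

Next, $H$ is nonincreasing. Otherwise, as it tends to $-\infty$ at $+\infty$, it would have a local maximum. In any neighbourhood of a local maximum of a continuous function there are $x<x'$ with $H(x)=H(x')=\min_{[x,x']}H$. By \eqref{tree} and \eqref{liouville} this contradicts (b).

Therefore \eqref{tree}, \eqref{liouville} and \eqref{Gamma} give $|\chi(x')-\chi(x)|\le2(H(x)-H(x'))$. Summing over partitions and using the arclength parametrization, we get $x'-x\le2(H(x)-H(x'))$. So $H(x)+x/2=h(m_+(x))$ is constant. By \eqref{PL} this constant lies between $\log|m_+(x,i)|$ and $0$ for all $x$, hence it vanishes. The same argument applies to $m_-$, and we conclude that
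$$h(y_\pm(x))=\mp x/2.$$

Finally, write $y_-(x)=g(x)y_+(x)+Du(x)$ with $g(x)=\det(y_-(x),u(x))$. Then $h(g(x))\le x$ and $g(0)=g(x)+Dk(0,x)$. For $x<0$, \eqref{cocycle} gives $h(k(0,x))\le0$. Letting $x\to-\infty$ we find $h(g(0))\le h(D)$. Hence $0=h(y_-(0))\le h(D)\le0$.
\end{proof}

\section{The construction of the binormal flow for all times}\label{sflow}

For a regular solution of \eqref{BF} the system
\begin{equation}\label{lax}
\Psi_x=\frac{i\lambda}2[T]\Psi,\qquad\Psi_t=\frac i2\big(\lambda[\chi_t]+\lambda^2[T]\big)\Psi,\qquad\Psi(0,0,\lambda)=I
\end{equation}
is compatible (see the Appendix), and the curve is recovered from
\begin{equation}\label{sym}
\partial_\lambda\Psi(t,x,0)=\frac i2[\chi(t,x)-\chi(0,0)].
\end{equation}
We shall characterize $\Psi$ in terms of the initial curve alone, in a way that passes to the limit.

\subsection{Extended frames}
For $z=(t,x)$ set $\Theta(z,\lambda)=(\lambda x+\lambda^2t)/2$. Let $\chi_0\in\X_{\rm red}$, and let $M_0(\lambda)$ be the matrix with columns $m_+(0,\lambda)$ and $m_-(0,\lambda)$. An \emph{extended frame of $\chi_0$ at $z$} is an entire matrix $\Psi(z,\cdot)$, with values in $SU(2)$ on $\R$ and equal to $I$ at $\lambda=0$, such that both columns of
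\begin{equation}\label{M}
M(z,\lambda)=\Psi(z,\lambda)M_0(\lambda)e^{-i\Theta(z,\lambda)\sigma_3}
\end{equation}
have norm at most one on $\CC_+$. We denote these columns by $m_\pm(z,\lambda)$. Notice that $\det M=D$, and that the definition does not depend on the choice of the Jost solutions.

\begin{lemma}\label{unique}
There is at most one extended frame at each point. If there is one at $z$ and at $z'$, then $\Gamma(z',z)=\Psi(z')\Psi(z)^{-1}$ satisfies, for all $\kappa>0$ and $|\lambda|\le\kappa$,
\begin{equation}\label{bound}
\log|\Gamma(z',z,\lambda)|\le C\Big(1+\kappa|x'-x|+\kappa^2|t'-t|+\log\frac1{|D(4i\kappa)|}\Big),
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
For two frames at $z$ we have $\tilde\Psi\Psi^{-1}=\tilde MM^{-1}$. This matrix has mean type at most $-h(D)=0$, so it equals $I$ by \eqref{liouville}.

By \eqref{M}, $|\Gamma(z',z,\lambda)|\le2e^{|\Im\Theta(z'-z,\lambda)|}/|D(\lambda)|$ on $\CC_+$. The function $\log|\Gamma|$ is subharmonic on $\CC$, nonnegative, and invariant under conjugation. So for $|\lambda|\le\kappa$ it is bounded by a constant times its mean over the upper half of the disc of radius $2\kappa$. On the other hand, the Poisson inequality for $\log|D|$ in $\{\Im\lambda>\eta\}$ gives, for $0<\eta<2\kappa$,
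$$\frac1\kappa\int_{-2\kappa}^{2\kappa}\log\frac1{|D(\xi+i\eta)|}\,d\xi\le C\log\frac1{|D(4i\kappa)|}.$$
Integrating in $\eta$ we obtain \eqref{bound}.
\end{proof}

\subsection{Regular solutions}

\begin{lemma}\label{regular}
Let $\chi$ be a regular solution on a compact interval of time containing $0$, with $\chi(0)\in\X$. Then the solution of \eqref{lax} is the extended frame of $\chi(0)$.
\end{lemma}

\begin{proof}
The curve $\chi(0)$ is locally injective, hence reduced. Fix $\lambda\in\CC_+$ and let $m=e^{-i\Theta}\Psi\,m_+(0,\lambda)$. By \eqref{mono}, it is enough to prove that $|m(t,x_j)|\to1$ for some sequence $x_j\to+\infty$. The other column is treated in the same way.

Let $K$ bound the curvature, and therefore $|\chi_t|$. Along some sequence $x_j\to+\infty$, the solutions $\chi(t,x+x_j)-\chi(0,x_j)$ and their tangents converge locally uniformly. The limit $\chi^\infty$ solves \eqref{BF} in distributions and satisfies $|T^\infty_x|\le K$. Since $\beta_{\chi(0)}$ tends to zero at infinity, $T^\infty(0,\cdot)$ is a constant vector $p$. For a real test function $\phi(x)$, the identity $|T^\infty-p|^2=2-2T^\infty\cdot p$ gives
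$$\Big|\frac d{dt}\|\phi(T^\infty-p)\|_{L^2}^2\Big|=4\Big|\int\phi\phi'\,p\cdot(T^\infty\wedge T^\infty_x)\Big|\le4K\|\phi'\|_{L^2}\|\phi(T^\infty-p)\|_{L^2}.$$
Hence $\|\phi(T^\infty(t)-p)\|_{L^2}\le2K|t|\|\phi'\|_{L^2}$. Dilating $\phi$ we get $T^\infty\equiv p$, and so $\chi^\infty_t\equiv0$.

Now $m(\cdot,x_j)$ solves $m_t=\frac i2(\lambda[\chi_t]+\lambda^2([T]-1))m$. The coefficients are bounded and converge weakly-$*$ to $\frac i2\lambda^2([p]-1)$. Along a subsequence, $m(0,x_j)=m_+(x_j,\lambda)$ tends to a unit vector $u$. At $t=0$ the function $T-\nu$ is Lipschitz, and square integrable near $+\infty$ by \eqref{mono}, so it tends to zero. This means that $[p]u=u$. The solution of the limit equation is therefore constant, and $m(t,x_j)\to u$.
\end{proof}

\subsection{The passage to the limit: proof of Theorem \ref{flow}}\label{limit}
The first assertion is contained in Proposition \ref{type}.

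Smooth curves with compactly supported curvature are dense in $\X$. Indeed, we first continue $\chi_0$ beyond $x=L+1$ by a half-line parallel to $\chi_0(L+1)-\chi_0(L)$. The new function $\beta$ is at most $\beta_{\chi_0}(L)$ on $[L,L+1]$ and vanishes afterwards. We do the same on the left, and then approximate the tangent in $L^2$, on a compact interval, by smooth unit vector fields. For these curves the cubic NLS has a global solution in the Schwartz class. So there is a global regular solution of \eqref{BF}, and by Lemma \ref{regular} there are extended frames at all points.

\medskip\noindent\emph{Convergence of the frames.} Let $\chi_{0,j}\to\chi_0$ in $\X_{\rm red}$, assume that each $\chi_{0,j}$ has extended frames $\Psi_j$ at all points, and let $z_j\to z$. By Lemma \ref{jost}(c), along a subsequence $M_{0,j}\to M_0$ and $D_j\to D$. As $D(4i\kappa)\ne0$ for arbitrarily large $\kappa$, \eqref{bound} shows that $\Psi_j(z_j,\cdot)$ is a normal family on $\CC$. Any limit is an extended frame of $\chi_0$ at $z$. By uniqueness,
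\begin{equation}\label{conv}
\Psi_j\to\Psi\quad\text{locally uniformly on }\R^2\times\CC.
\end{equation}
By density, every $\chi_0\in\X_{\rm red}$ has extended frames at all points, and so \eqref{conv} holds for every convergent sequence of $\X_{\rm red}$. We define $\chi(t)=S(t)\chi_0$ by \eqref{sym}, with $\chi(0,0)=\chi_0(0)$. Then $\chi_j\to\chi$ locally uniformly on $\R^2$, $\chi(0)=\chi_0$, and regular solutions are orbits of $S$ by Lemma \ref{regular}.

\medskip\noindent\emph{The orbit stays in $\X_{\rm red}$.} Fix $t$. By approximation with smooth solutions, $T=\chi_x(t)$ satisfies $|T|\le1$ and the first equation of \eqref{lax} holds. So $m_\pm(t,\cdot)$ satisfy \eqref{m}, and $|D|\le|m_+|\le1$. The first equality in \eqref{mono} does not require $|T|=1$. At $\lambda=i\kappa$, with $D(i\kappa)\neq0$, it gives
$$\int_\R(1-|T|)\le\int_\R(1-T\cdot\nu)\le\frac2\kappa\log\frac1{|D(i\kappa)|}.$$
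Since $h(D)=0$, we get $|T|=1$ almost everywhere. The same inequality, with \eqref{nu} and \eqref{beta}, shows that $\chi(t)\in\X$. Let $\tilde m_\pm$ and $\tilde D$ be the Jost solutions and the Wronskian of $\chi(t)$. By Lemma \ref{jost}(a),
\begin{equation}\label{fpm}
m_\pm(t,\cdot)=f_\pm\tilde m_\pm,\qquad|f_\pm|\le1,\qquad D=f_+f_-\tilde D.
\end{equation}
So $h(\tilde D)=0$ and $\chi(t)$ is reduced.

\medskip\noindent\emph{The group law and the continuity.} Let $\tilde\Psi$ be the extended frame of $\chi(t)$. By \eqref{fpm}, $\tilde\Psi(t',x)\Psi(t,0)$ is an extended frame of $\chi_0$ at $(t+t',x)$. Differentiating at $\lambda=0$ gives $S(t')S(t)=S(t+t')$. We can therefore exchange the roles of $\chi_0$ and $\chi(t)$ in \eqref{fpm}, and we find $|D|=|\tilde D|$ and $|f_\pm|\equiv1$. Thus $m_\pm(t,\cdot)$ are Jost solutions of $\chi(t)$.

If now $\chi_{0,j}\to\chi_0$ and $t_j\to t$, then Lemma \ref{jost}(c) and \eqref{conv} give $|m_{j,\pm}(t_j,\pm L,i)|\to|m_\pm(t,\pm L,i)|$, which is close to one for $L$ large. By the lower bound in Lemma \ref{jost}(b), the tails of $\beta_{\chi_j(t_j)}$ are uniformly small. Hence $\chi_j(t_j)\to\chi(t)$ in $\X$. The uniqueness of $S$ follows from the density of smooth curves, and Theorem \ref{flow} is proved.\qed

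\subsection{The selfsimilar solution}\label{selfsim}
The broken line $\chi_a(0)$ is injective by \eqref{angle}. By \eqref{rates} and \eqref{beta}, $\chi_a(t)\in\X$ and $\chi_a(t)\to\chi_a(0)$ in $\X$ as $t\to0$. Since $\chi_a$ is regular for $t\ne0$, Theorem \ref{flow} gives $\chi_a(t)=S(t)\chi_a(0)$ for all $t\in\R$.

The Jost solutions of $\chi_a(0)$ at $x=0$ are constant unit vectors $u_\pm$ with $[A_a^\pm]u_\pm=\pm u_\pm$. Hence the matrix $M_a=(m_{a,+},m_{a,-})$ given by \eqref{M} is entire in $\lambda$, its columns are unit vectors for real $\lambda$, and its determinant is a constant $d$ with
$$|d|=|\det(u_+,u_-)|=\sin\frac\theta2>0.$$
In particular $|M_a^{-1}|\le\sqrt2/|d|$ for $\Im\lambda\ge0$, uniformly in $z$.

\section{Scattering around the selfsimilar filament function}\label{sscatt}

We identify the frame \eqref{frame} with a matrix $F(x)\in SU(2)$ such that (see the Appendix)
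\begin{equation}\label{F}
F'=Q_\psi F,\qquad Q_\psi=\frac12\begin{pmatrix}0&\overline\psi\\-\psi&0\end{pmatrix},\qquad[T]=F^{-1}\sigma_3F.
\end{equation}
Then $\Phi_\psi(x',x,\lambda)=F(x')\Gamma(x',x,\lambda)F(x)^{-1}$ is the transfer matrix of
\begin{equation}\label{ZS}
\varphi'=\Big(\frac{i\lambda}2\sigma_3+Q_\psi\Big)\varphi.
\end{equation}
For $w\in\mathcal C_c^\infty(-L,L)$ and $\lambda\in\R$ we define
$$\delta_w(\lambda)=|\Phi_{\psi_a+w}(L,-L,\lambda)-\Phi_{\psi_a}(L,-L,\lambda)|.$$
By unitarity, $\delta_w\le2$ and $\delta_w$ does not depend on $L$. The aim of this section is the following estimate.

\begin{proposition}\label{direct}
Let $s$ and $\gamma$ be as in Theorem \ref{stab}. For all $w\in\mathcal C_c^\infty(\R)$ and $\kappa\ge1$,
$$\int_\R\frac{\delta_w(\xi)}{\kappa+|\xi|}\,d\xi\le C\|w\|_{H^s}\,\kappa^{-\gamma}.$$
\end{proposition}

We shall often use that a real linear combination of matrices of $SU(2)$ is a nonnegative multiple of a matrix of $SU(2)$. Its norm is thus attained on every unit vector.

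\subsection{The unperturbed system}
For $\psi=\psi_a$, the substitution $\varphi(x)=e^{-ix^2\sigma_3/8}Y(x+2\lambda)$ turns \eqref{ZS} into
$$Y'(\zeta)=\Big(\frac{i\zeta}4\sigma_3+\frac{ia}2\sigma_2\Big)Y(\zeta).$$
This system has at infinity an irregular singular point of rank two, with distinct leading eigenvalues. Its formal fundamental solution is therefore the asymptotic expansion of a true one in any sector of opening less than $\pi/2$ \cite[Theorem 12.3]{Wa}. So there is an entire fundamental solution with
$$Y(\zeta)=\big(I+O(1/|\zeta|)\big)\,e^{i\zeta^2\sigma_3/8}\,\zeta^{ia^2\sigma_3/2},\qquad|\arg\zeta|\le\pi/8,\quad\zeta\to\infty.$$
On the real line $Y^*Y$ and $\det Y$ are constant, so $Y\in SU(2)$ there. We set
$$P(x,\lambda)=e^{-ix^2\sigma_3/8}\,Y(x+2\lambda)\,e^{-i(\lambda x+\lambda^2)\sigma_3/2}.$$
Then $Pe^{i\lambda x\sigma_3/2}$ solves \eqref{ZS} with $\psi=\psi_a$, $\det P=1$, and $P\in SU(2)$ for real $\lambda$. For $x\ge0$ and $|\lambda|\le4$,
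\begin{equation}\label{P}
|P|+|P^{-1}|+|P_x|\le C,\qquad|P_{12}|+|P_{21}|\le\frac C{1+x}.
\end{equation}
The bound on $P_x$ comes from the equation, since $|\psi_a|=a$. Also, $|P_{11}(x,\lambda)|\to1$ as $x\to+\infty$.

\subsection{Estimates for $|\lambda|\le1$}

\begin{lemma}\label{local}
Let $0<r<\frac12$. For all $w\in\mathcal C^\infty_c(\R)$,
$$\int_{-1}^1\delta_w(\lambda)^2d\lambda\le C(a,r)\|w\|_{H^{-r}}^2.$$
\end{lemma}

\begin{proof}
We may assume that $\varepsilon=\|w\|_{H^{-r}}\le1$. We have $\delta_w\le\delta_++\delta_-$, where
$$\delta_\pm(\lambda)=|\Phi_{\psi_a+w}(0,\pm L,\lambda)-\Phi_{\psi_a}(0,\pm L,\lambda)|.$$
The map
\begin{equation}\label{reflect}
\varphi(x)\mapsto\sigma_1\overline{\varphi(-x)}
\end{equation}
changes $(\lambda,\psi(x))$ into $(-\overline\lambda,\psi(-x))$ in \eqref{ZS}. As $\psi_a$ is even, it is enough to treat $\delta_+$.

Extend $P$ evenly in $x$, and set $W=w\mathbf 1_{(0,\infty)}$, $V=P^{-1}Q_WP$ and $f^0=(1,0)$. For $x\ge0$, the function $\varphi=e^{i\lambda x/2}Pf$ solves \eqref{ZS} with $\psi=\psi_a+w$, and $f=f^0$ for $x\ge L$, if $f$ solves the Volterra equation
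$$f=f^0+\mathcal Kf,\qquad\mathcal Kf(x)=-\Big(\int_x^\infty(Vf)_1\,dy,\ \int_x^\infty e^{i\lambda(y-x)}(Vf)_2\,dy\Big).$$
Define the entire functions
$$\alpha(\lambda)=f_1(0,\lambda),\qquad\alpha_1(\lambda)=(\mathcal Kf^0)_1(0)=-\int_0^\infty V_{11}\,dy,\qquad g=\alpha-1-\alpha_1.$$
For real $\lambda$ we have $|f|=1$ and $\delta_+=|f(0)-f^0|$. Moreover $V$ is skew-adjoint, so $\alpha_1$ is purely imaginary. Hence
\begin{equation}\label{trace}
\delta_+^2=2-2\Re\alpha=-2\Re g\qquad\text{on }\R.
\end{equation}

We estimate $g$ for $|\Re\lambda|\le3$ and $0<\eta=\Im\lambda\le1$. Let $Z$ be the space of bounded functions with derivative in $H^{-r}$. We claim that
\begin{equation}\label{K}
\|\mathcal Kf\|_{Z\times H^{1-r}}\le\frac C\eta\|W\|_{H^{-r}}\|f\|_{Z\times H^{1-r}}.
\end{equation}
We use that bounded Lipschitz functions, elements of $Z$ or of $H^{1-r}$, and indicator functions of intervals are multipliers of $H^{-r}$ (see the Appendix). By \eqref{P}, the entries of $V$ have the form $p_1W+p_2\overline W$ with $p_1,p_2$ bounded and Lipschitz. Therefore $\|Vf\|_{H^{-r}}\le C\|W\|_{H^{-r}}\|f\|$. This bounds the derivative of $(\mathcal Kf)_1$. It also bounds $(\mathcal Kf)_2$, which is obtained from $(Vf)_2$ by a Fourier multiplier of modulus $|\xi+\lambda|^{-1}\le C\eta^{-1}(1+|\xi|)^{-1}$.

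It remains to bound $(\mathcal Kf)_1$ in $L^\infty$. The integral of $V_{12}f_2$ is estimated by duality, because $f_2\in H^{1-r}\subset H^r$. In
$$V_{11}=\tfrac12\big(P_{11}P_{12}W+P_{22}P_{21}\overline W\big)$$
each of the two coefficients $p$ is Lipschitz and $O((1+|x|)^{-1})$. So
$$\|p(\cdot+k)-p\|_{L^2}^2\le C\int\min(k^2,x^{-2})\,dx\le C|k|,\qquad|k|\le1,$$
and $p$ is bounded in $H^r$, since $r<\frac12$. The integral of $V_{11}f_1$ is then also estimated by duality, and \eqref{K} is proved. We have shown along the way that $|\alpha_1|\le C\varepsilon$.

If $\varepsilon/\eta$ is less than a small constant, the Neumann series gives
\begin{equation}\label{g}
|g(\lambda)|\le C\varepsilon^2/\eta^2.
\end{equation}
Otherwise we use that $|Pf|$ is nondecreasing on $x\ge0$, by \eqref{mono}. With \eqref{P} this gives $|\alpha|\le C$. So $|g|\le C$, and \eqref{g} holds again.

By \eqref{g}, the third primitive of $g$ based at $\lambda=i$ is bounded by $C\varepsilon^2$ on the whole rectangle, up to the real axis. Let $\phi\in\mathcal C_c^\infty(-2,2)$ be nonnegative and equal to one on $[-1,1]$. Three integrations by parts give $|\int g\phi|\le C\varepsilon^2$, and we conclude by \eqref{trace}.
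\end{proof}

\subsection{Estimates for large $\lambda$: proof of Proposition \ref{direct}}\label{galilei}
Let $\xi\in\R$. If $\varphi$ solves \eqref{ZS} with parameter $\lambda+\xi$, then $e^{-i(\xi x-\xi^2)\sigma_3/2}\varphi(x-2\xi)$ solves it with parameter $\lambda$ and potential
$$\psi^\xi(x)=e^{i(\xi x-\xi^2)}\psi(x-2\xi).$$
Since $\psi_a^\xi=\psi_a$, we have $\delta_w(\lambda+\xi)=\delta_{w^\xi}(\lambda)$. We apply Lemma \ref{local} with $r=\gamma-s\in(0,\frac12)$. For $N\ge1$,
\begin{align*}
\int_{-N}^N\delta_w^2&\le C\int_{-2N}^{2N}\|w^\xi\|_{H^{-r}}^2d\xi\le C\int|\hat w(k)|^2\int_{-2N}^{2N}\frac{d\xi}{(1+|k+\xi|)^{2r}}\,dk\\
&\le CN\int\frac{|\hat w(k)|^2}{(N+|k|)^{2r}}\,dk\le CN^{1-2\gamma}\|w\|_{H^s}^2.
\end{align*}
Hence $N^{-1}\int_{-N}^N\delta_w\le CN^{-\gamma}\|w\|_{H^s}$. We sum over $N=2^j\kappa$, $j\ge0$.\qed

\section{The formation of the singularity}\label{ssing}

In the first two subsections we assume that $w\in\mathcal C_c^\infty(-L,L)$. The constants depend only on $a,s,\gamma$. The general case is obtained in \S\ref{rough}.

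\subsection{The field of rotations}\label{rot}
Let $F$ and $F_a$ be the frames \eqref{F} of $\chi(1)$ and $\chi_a(1)$, with $F(0)=F_a(0)$. The curve $\chi(1)$ is smooth, and on each half-line $\pm x\ge L$ it is a rigid copy of $\chi_a(1)$. So it belongs to $\X_{\rm red}$, and we can choose its Jost solutions so that
\begin{equation}\label{norm}
F(x)m_\pm(1,x,\lambda)=F_a(x)m_{a,\pm}(1,x,\lambda),\qquad\pm x\ge L.
\end{equation}
They are entire in $\lambda$. Let $M(z,\lambda)$ be their evolution \eqref{M}, started at $t=1$, and define
$$E(z,\lambda)=M(z,\lambda)M_a(z,\lambda)^{-1}.$$
By \S\ref{selfsim}, $E(z,\cdot)$ is entire and bounded on $\CC_+$, and $\det E=D/d$. By \eqref{M},
\begin{equation}\label{intertwine}
\Gamma(z',z)E(z)=E(z')\Gamma_a(z',z).
\end{equation}

Let $\lambda$ be real. At $z=(1,L)$, \eqref{norm} gives $Fm_+=F_am_{a,+}$ and $|Fm_--F_am_{a,-}|\le\delta_w(\lambda)$. Hence $|E-F^{-1}F_a|\le C\delta_w(\lambda)$ at this point. Since $\Gamma$ and $\Gamma_a$ belong to $SU(2)$, \eqref{intertwine} yields
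\begin{equation}\label{dist}
\operatorname{dist}\big(E(z,\lambda),SU(2)\big)\le C\delta_w(\lambda)\qquad\text{for all }z\in\R^2,\ \lambda\in\R.
\end{equation}

For a matrix function set $B^\sharp(\lambda)=\sigma_2\overline{B(\overline\lambda)}\sigma_2$. This operation is multiplicative and isometric, and it fixes $\Gamma$ and $\Gamma_a$. The constant matrices that it fixes are the nonnegative multiples of elements of $SU(2)$. Let $\mathcal E$ be equal to $E$ in the upper half-plane and to $E^\sharp$ in the lower one. It is bounded and satisfies \eqref{intertwine}. Its jump $J=E-E^\sharp$ across $\R$ is smooth, and $|J|\le C\delta_w$ by \eqref{dist}.

Denote by $\langle\cdot\rangle_\kappa$ the mean over the disc $|\lambda|\le\kappa$. We have $\langle|\xi-\lambda|^{-1}\rangle_\kappa\le C/(\kappa+|\xi|)$. By Proposition \ref{direct}, the Cauchy integral
$$\mathcal J(z,\lambda)=\frac1{2\pi i}\int_\R\frac{J(z,\xi)}{\xi-\lambda}\,d\xi$$
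converges, and $\langle|\mathcal J|\rangle_\kappa+|\mathcal J(z,i\kappa)|\le C\mu\kappa^{-\gamma}$ for $\kappa\ge1$. By Plemelj's formula $\mathcal E-\mathcal J$ is entire. The means of its norm over large discs are bounded, so it is a constant matrix $U(z)$. We have obtained
\begin{equation}\label{EU}
\big\langle|\mathcal E(z,\cdot)-U(z)|\big\rangle_\kappa+|E(z,i\kappa)-U(z)|\le C\mu\kappa^{-\gamma},\qquad z\in\R^2,\ \kappa\ge1.
\end{equation}

\begin{lemma}
We have $U(1,0)=I$, and $U(z)\in SU(2)$ for all $z$.
\end{lemma}

\begin{proof}
The means $\langle\mathcal E\rangle_\kappa$ are fixed by $\sharp$, and so is their limit $U(z)$. Also $\det U(z)=\lim D(i\kappa)/d$ does not depend on $z$. It is therefore enough to prove that $U(1,0)=I$.

For a continuous $\psi$, the matrix $B(x)=e^{-\kappa(L-x)/2}\Phi_\psi(x,L,i\kappa)$ solves $B'=(\frac\kappa2(1-\sigma_3)+Q_\psi)B$, and $|B|\le1$ on $[0,L]$. So its second row is $O(e^{-\kappa(L-x)}+\kappa^{-1})$, and then its first row is $(1,0)+O(\kappa^{-1})$. The limit of $B(0)$ as $\kappa\to\infty$ is thus the same for $\psi_a+w$ and for $\psi_a$. By \eqref{norm} and $F(0)=F_a(0)$, at $z=(1,0)$ and $\lambda=i\kappa$ we get
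$$(E-I)m_{a,+}=m_+-m_{a,+}\longrightarrow0.$$
Hence $(U(1,0)-I)m_{a,+}\to0$. As $|m_{a,+}|\ge|d|$ and $U(1,0)-I$ is a multiple of a unitary matrix, it vanishes.
\end{proof}

We define the rotation $R(z)$ by $[R(z)p]=U(z)[p]U(z)^{-1}$.

\subsection{Estimates on the increments}\label{incr}
Let $0<\rho\le1$ be as in Theorem \ref{stab}, and $\kappa=1/\rho$. Since \eqref{holder} is trivial when $\mu\rho^\gamma>c$, we assume that $\mu\rho^\gamma\le c$. For $c$ small, \eqref{EU} gives
$$|D(4i\kappa)|=|d|\,|\det E(z,4i\kappa)|\ge|d|/2.$$
By Lemma \ref{unique}, both $\Gamma=\Gamma(z',z)$ and $\Gamma_a=\Gamma_a(z',z)$ are then bounded by $C$ on $|\lambda|\le\kappa$. In particular $|\chi_a(z')-\chi_a(z)|\le C\rho$, by \eqref{sym} and Cauchy's estimate. Consider the entire function $B=\Gamma U(z)-U(z')\Gamma_a$. By \eqref{intertwine},
$$B=\Gamma\big(U(z)-\mathcal E(z)\big)+\big(\mathcal E(z')-U(z')\big)\Gamma_a,$$
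so \eqref{EU} implies
$$|B(0)|+\kappa|\partial_\lambda B(0)|\le C\langle|B|\rangle_\kappa\le C\mu\rho^\gamma.$$
On the other hand,
$$B(0)=U(z)-U(z'),\qquad\partial_\lambda B(0)=\frac i2\Big([\chi(z')-\chi(z)]\,U(z)-U(z')\,[\chi_a(z')-\chi_a(z)]\Big).$$
The first identity gives \eqref{holder}. In the second one we can replace $U(z')$ by $U(z)$ with an error $C\mu\rho^{1+\gamma}$, and we obtain \eqref{taylor}.

\subsection{Rough perturbations: proof of Theorem \ref{stab} (i)--(iii)}\label{rough}
Let $w\in H^s$, and take $w_j\in\mathcal C_c^\infty$ with $w_j\to w$ in $H^s$ and $\|w_j\|_{H^s}\le\mu$. The curves $\chi_j(1)$ converge locally uniformly to $\chi(1)$, see the Appendix. Let us check that they converge in $\X$.

Let $r=\gamma-s$. Indicator functions of half-lines are uniformly bounded multipliers of $H^{-r}$, and $\{w_j\}$ is relatively compact in this space. By density of $\mathcal C_c^\infty$,
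$$\sup_j\|w_j\mathbf 1_{(x_0,\infty)}\|_{H^{-r}}\longrightarrow0\qquad\text{as }x_0\to+\infty.$$
Let $f^{(j)}$ be the function $f$ of the proof of Lemma \ref{local}, for $w_j$ and $\lambda=i$. Its value at $x_0$ only depends on $W=w_j\mathbf 1_{(x_0,\infty)}$. So \eqref{K} shows that $f^{(j)}(x_0)\to f^0$ as $x_0\to\infty$, uniformly in $j$. Now $F_j^{-1}Pf^{(j)}$ solves the equation of $m_{j,+}(\cdot,i)$ on $x\geq 0$, and its norm tends to one. Hence these two solutions agree up to a factor of modulus one, and $|m_{j,+}(x_0,i)|\to1$ uniformly in $j$. By Lemma \ref{jost}(b), the tails of $\beta_{\chi_j(1)}$ at $+\infty$ are uniformly small. The same is true at $-\infty$ by \eqref{reflect}.

Thus $\chi(1)\in\X$ and $\chi_j(1)\to\chi(1)$ in $\X$. The curve $\chi(1)$ is of class $\mathcal C^1$, so it is reduced. By Theorem \ref{flow}, $\chi_j\to\chi$ locally uniformly on $\R^2$. By \eqref{holder} a subsequence of $R_j$ converges locally uniformly, and \eqref{holder} and \eqref{taylor} pass to the limit.

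Letting $x'\to x$ with $t'=t$ in \eqref{taylor} gives (i), because $T_a$ is continuous away from $(0,0)$. Part (ii) follows from (i), \eqref{holder}, \eqref{taylor} and \eqref{rates}. Finally $T(0,x)=R(0,x)A_a^\pm$ for $\pm x>0$, so (iii) follows from \eqref{holder} and $R(1,0)=I$.\qed

\section{Further properties of the binormal flow}\label{sfurther}

\subsection{Regularity for positive times: proof of Theorem \ref{stab} (iv)}
We have to show that the focusing equation \eqref{GP} has global solutions for large data. With a constant coefficient instead of $1/2\tau$ this was recently proved by Athanassoulis \cite{At}; see also \cite{KWXZ}. Here it follows from the equicontinuity of the tangent vector.

Let $v=a+u$ be the solution of \eqref{GP} with $u(1)=e^{iy^2/4}\overline w\in H^k$, on its maximal interval $\mathcal I\subset(0,\infty)$. By the standard local theory, it is enough to bound $\|u\|_{H^1}$ on $\mathcal I\cap[\tau_0,\tau_1]$ for all $0<\tau_0<1<\tau_1$. The constants below may depend on $\tau_0$, $\tau_1$ and $\|w\|_{L^2}$.

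For $1/t\in\mathcal I$, the function \eqref{pc} is the filament function of a regular solution issued from $\chi(1)$, which is $\chi$ by Theorem \ref{flow}. The same applies to each translate $v(\tau,\cdot+y_0)$, whose perturbation has the same $L^2$ norm. By (i) and \eqref{holder} with $s=0$, the corresponding tangents have a modulus of continuity in $x$ which is independent of $y_0$ and of $1/t\in\mathcal I\cap[\tau_0,\tau_1]$.

On an interval of length $\ell$ where the oscillation of $T$ is at most $o$, the Gagliardo--Nirenberg inequality reads
$$\int|T_x|^4\le Co^2\Big(\int|T_{xx}|^2+\ell^{-3}o^2\Big).$$
Here $|T_x|=|\psi|$ and $|T_{xx}|^2=|\psi_x|^2+|\psi|^4$. Choosing $\ell$ small we get, for any $\eta>0$, that $\int_0^t|\psi|^4dx\le\eta\int_0^t|\psi_x|^2dx+C_\eta$. In terms of $u$, and after renaming $\eta$, this gives on every interval $I=[y_0,y_0+1]$
$$\int_I|u|^4\le\eta\int_I|u_y|^2+C_\eta\Big(1+\int_I|u|^2\Big).$$
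The term $1$ can be dropped. This is clear if $\int_I|u|^2\ge1$, and otherwise it follows from $\int_I|u|^4\le\|u\|_{L^\infty(I)}^2$ and the Sobolev inequality. Summing over the intervals,
\begin{equation}\label{L4}
\|u\|_{L^4}^4\le\eta\|u_y\|_{L^2}^2+C_\eta\|u\|_{L^2}^2.
\end{equation}
Let $\mathcal H=\frac12\int|u_y|^2-\frac1{8\tau}\int(|v|^2-a^2)^2$. Equation \eqref{GP} gives
$$\frac{d\mathcal H}{d\tau}=\frac1{8\tau^2}\int(|v|^2-a^2)^2,\qquad\frac d{d\tau}\|u\|_{L^2}^2=\frac a\tau\int(|v|^2-a^2)\,\Im u.$$
By \eqref{L4}, both derivatives are $O(\|u\|_{H^1}^2)$, and $\mathcal H+C\|u\|_{L^2}^2$ is comparable to $\|u\|_{H^1}^2$ for $C$ large. Gronwall's lemma ends the proof of Theorem \ref{stab}.\qed

\subsection{Initial data with a corner}\label{ivp}
Any two distinct and non-opposite unit vectors are, up to a rotation, $A_a^+$ and $A_a^-$ for some $a>0$. So the next statement covers every corner.

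\begin{proposition}
Let $\chi_0$ be a curve with $\chi_0'(0^\pm)=A_a^\pm$, whose filament functions on the two half-lines are the restrictions of some $w\in H^s(\R)$, $-\frac12<s\le0$. Then $\chi_0\in\X_{\rm red}$, and $\chi(t)=S(t)\chi_0$ satisfies \eqref{holder}, \eqref{taylor} and (i)--(iii) of Theorem \ref{stab}, with $R(0,0)=I$.
\end{proposition}

\begin{proof}
We repeat \S\ref{sscatt} and \S\ref{ssing} at time $0$ instead of time $1$. The frame $F_a$ is now constant on each half-line, and we choose it so that $F_a(0^\pm)=F(0^\pm)$. On the half-lines $\psi_a$ is replaced by $0$, and $P$ by $I$. The two transfer matrices from $-L$ to $L$ contain the same unitary factor $F(0^+)F(0^-)^{-1}$, so $\delta_w\le\delta_++\delta_-$ still holds. In \S\ref{galilei} we use $w^\xi=e^{i\xi x}w$, which shifts the argument of $\delta_+$ and of $\delta_-$ by $\xi$. In \S\ref{rough}, $\chi_0$ is locally injective because it is piecewise $\mathcal C^1$ and $A_a^+\ne-A_a^-$. Nothing else changes.
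\end{proof}

\subsection{Optimality of the exponents}\label{sharp}
Let $\phi\in\mathcal C_c^\infty(\R)$ be equal to one near the origin, and $w_N=(\phi(\cdot/N)-1)\psi_a$. The dyadic piece of $\psi_a$ located at $|x|\sim N$ has norm $O(N^{1/2})$ in $L^2$ and, after an integration by parts, $O(N^{-1/2})$ in $H^{-1}$. By interpolation and summation, $w_N\to0$ in $H^s$ for every $s<-\frac12$. But $\psi_a+w_N\in\mathcal C_c^\infty$, so the corresponding solution is smooth for all times and no corner appears.

Next let $f\in\mathcal C_c^\infty(-1,1)$ be real with $f(0)=1$, and $w=\partial_x(f(x/\rho))$. Between $x=-\rho$ and $x=0$ the tangent of $\chi(1)$ turns by an angle $1+O(a\rho)$, while that of $\chi_a(1)$ turns by $O(a\rho)$. So any $R$ with $T=RT_a$ varies there by a fixed amount when $\rho$ is small. For $-\frac12\le s\le0$ we have $\|w\|_{H^s}\le\rho^{-s-\frac12}\|f\|_{\dot H^{s+1}}$. Hence \eqref{holder} is false for $\gamma>s+\frac12$. Moreover $\|f\|_{\dot H^{1/2}}$ can be taken arbitrarily small. Therefore no ball of $H^{-1/2}$ centered at the origin gives an equicontinuous family of rotations.

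\subsection{The weak form of the equation}\label{weak}
Let $\chi(t)=S(t)\chi_0$ with $\chi_0\in\X_{\rm red}$. Let $X$ be a smooth vector field on $\R^3$ that vanishes near the points $\chi(t,x_1)$ and $\chi(t,x_2)$, $t_1\le t\le t_2$. Then
$$\Big[\int_{x_1}^{x_2}X(\chi)\cdot T\,dx\Big]_{t_1}^{t_2}=-\int_{t_1}^{t_2}\!\!\int_{x_1}^{x_2}T\cdot\big((T\cdot\nabla)\operatorname{curl}X\big)(\chi)\,dx\,dt,$$
which is the localized form of the identity used in \cite{JS} to define weak solutions. For a smooth solution, the time derivative of $\int X(\chi)\cdot T$ is $\int\operatorname{curl}X(\chi)\cdot(\chi_t\wedge T)$. Since $\chi_t\wedge T=T_x$, an integration by parts gives the formula. It extends to all orbits because the tangents of the approximating solutions converge in $L^2_{loc}$.

\section{Appendix}

\noindent\emph{The Lax pair.} Let $\mathcal U$ and $\mathcal V$ be the coefficients of the two equations in \eqref{lax}. As $[p][q]-[q][p]=2i[p\wedge q]$,
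$$\mathcal U_t-\mathcal V_x+\mathcal U\mathcal V-\mathcal V\mathcal U=\frac{i\lambda}2[T_t-\chi_{tx}]-\frac{i\lambda^2}2[T_x+T\wedge\chi_t].$$
This vanishes when $\chi_t=T\wedge T_x$. We solve the second equation along $x=0$, and then the first one for each $t$. The matrix $\Psi_t-\mathcal V\Psi$ solves the first equation and vanishes at $x=0$, so it is zero. Differentiating \eqref{lax} at $\lambda=0$ gives \eqref{sym}.

\medskip\noindent\emph{Multipliers.} Let $0<r<\frac12$. It is classical that multiplication by a bounded Lipschitz function, by a function of $H^{1-r}$, or by the indicator function of an interval is bounded on $H^r(\R)$, uniformly in the interval \cite{St}. By duality the same holds on $H^{-r}(\R)$. Let $Z$ be normed by $\|f\|_{L^\infty}+\|f'\|_{H^{-r}}$. The low frequency part of $f\in Z$ is bounded and Lipschitz, and its high frequency part is in $H^{1-r}$. So the elements of $Z$ are continuous, and they are multipliers too.

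\medskip\noindent\emph{Frames.} A matrix $F\in SU(2)$ defines a direct orthonormal frame by
$$[N_1]=F^{-1}\sigma_1F,\qquad[N_2]=F^{-1}\sigma_2F,\qquad[T]=F^{-1}\sigma_3F.$$
Computing the commutators of the $\sigma_k$ with $Q_\psi=\frac i2(\Re\psi\,\sigma_2-\Im\psi\,\sigma_1)$ shows that \eqref{F} is equivalent to \eqref{frame}.

Let now $\psi\in H^{-r}_{loc}$. For $I$ in a bounded region, $\|\mathbf 1_I\psi\|_{H^{-r}}$ tends to zero with the length of $I$, by density of smooth functions. So for a short interval $I$ and $x_0\in I$, the map $F\mapsto F_0+\int_{x_0}^xQ_{\mathbf 1_I\psi}F$ is a contraction of $Z$. Hence \eqref{F} has a unique solution in $H^{1-r}_{loc}$ with a given value at $x=0$. It depends continuously on $\psi$, locally uniformly in $x$, and it takes values in $SU(2)$ by approximation. This defines the $\mathcal C^1$ curve with filament function $\psi$.

\begin{thebibliography}{99}

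\bibitem{At} A. G. Athanassoulis, Global well-posedness for the focusing Gross--Pitaevskii equation in the one-dimensional Zhidkov space, arXiv:2611.34274.

\bibitem{BV1} V. Banica, L. Vega, On the stability of a singular vortex dynamics, Comm. Math. Phys. 286 (2009).

\bibitem{BV2} V. Banica, L. Vega, Scattering for 1D cubic NLS and singular vortex dynamics, J. Eur. Math. Soc. 14 (2012).

\bibitem{BV3} V. Banica, L. Vega, Stability of the self-similar dynamics of a vortex filament, Arch. Ration. Mech. Anal. 210 (2013).

\bibitem{BV4} V. Banica, L. Vega, The initial value problem for the binormal flow with rough data, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015); arXiv:1304.0996.

\bibitem{BV5} V. Banica, L. Vega, Evolution of polygonal lines by the binormal flow, Ann. PDE 6 (2020).

\bibitem{BD} R. Bessonov, S. Denisov, A spectral Szeg\H o theorem on the real line, Adv. Math. 359 (2020).

\bibitem{BM} D. Bilman, P. D. Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, Comm. Pure Appl. Math. 72 (2019).

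\bibitem{dB} L. de Branges, \emph{Hilbert Spaces of Entire Functions}, Prentice-Hall, 1968.

\bibitem{DMV} E. Danesi, P. Merino, L. Vega, The binormal flow: a toy model for turbulence, arXiv:2610.13457.

\bibitem{DaR} L. S. Da Rios, Sul moto d'un liquido indefinito con un filetto vorticoso di forma qualunque, Rend. Circ. Mat. Palermo 22 (1906).

\bibitem{DZ} P. Deift, X. Zhou, A steepest descent method for oscillatory Riemann--Hilbert problems, Ann. of Math. 137 (1993).

\bibitem{Gu} A. Gu\'erin, On self-similar singularity formation for the binormal flow, arXiv:2212.08569.

\bibitem{GRV} S. Guti\'errez, J. Rivas, L. Vega, Formation of singularities and self-similar vortex motion under the localized induction approximation, Comm. Partial Differential Equations 28 (2003).

\bibitem{HL} B. Hambly, T. Lyons, Uniqueness for the signature of a path of bounded variation and the reduced path group, Ann. of Math. 171 (2010).

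\bibitem{HKV} B. Harrop-Griffiths, R. Killip, M. Vi\c san, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi 12 (2024).

\bibitem{Ha} H. Hasimoto, A soliton on a vortex filament, J. Fluid Mech. 51 (1972).

\bibitem{JS} R. L. Jerrard, D. Smets, On the motion of a curve by its binormal curvature, J. Eur. Math. Soc. 17 (2015).

\bibitem{Ki} R. Killip, Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum, Int. Math. Res. Not. (2002).

\bibitem{Ko} N. Koiso, The vortex filament equation and a semilinear Schr\"odinger equation in a Hermitian symmetric space, Osaka J. Math. 34 (1997).

\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu, S. Zhang, Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.

\bibitem{Me} F. Medwed, Recovering the length of a path from its signature, arXiv:2611.08030.

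\bibitem{SW} G. Segal, G. Wilson, Loop groups and equations of KdV type, Publ. Math. IH\'ES 61 (1985).

\bibitem{St} R. S. Strichartz, Multipliers on fractional Sobolev spaces, J. Math. Mech. 16 (1967).

\bibitem{Sy} A. Sym, Soliton surfaces and their applications, Lecture Notes in Physics 239, Springer, 1985.

\bibitem{Ta} L. A. Takhtajan, Integration of the continuous Heisenberg spin chain through the inverse scattering method, Phys. Lett. A 64 (1977).

\bibitem{Wa} W. Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.

\bibitem{ZS} V. E. Zakharov, A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Soviet Phys. JETP 34 (1972).

\end{thebibliography}

\end{document}
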